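# Type II blow-up at prescribed and arbitrarily fast rates on every Riemannian three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct type II blow-up solutions of the focusing quintic wave equation at any point of any smooth Riemannian three-manifold, without symmetry or analyticity assumptions. The concentration scale can be prescribed in a class containing every power $t^{1+\nu}$ with $\nu>0$, scales oscillating between two different powers, and scales smaller than any given function. In the last case the solutions are smooth and compactly supported.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian three-manifold. We study
$$\partial_t^2u-\Delta_gu=u^5. \tag{1}$$
Blow-up is of *type II* if the energy norm stays bounded. We orient time so that blow-up occurs as $t\downarrow0$. Put
$$W(y)=(1+|y|^2/3)^{-1/2},\qquad W_\mu(x)=\mu^{-1/2}W(x/\mu).$$

### Previous results

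On Euclidean $\mathbb R^3$, Krieger, Schlag and Tataru [KST] constructed solutions concentrating $W_{\mu(t)}$ with $\mu=t^{1+\nu}$, $\nu>1/2$. Krieger and Schlag [KS] reached all $\nu>0$. Donninger, Huang, Krieger and Schlag [DHKS] obtained $\mu=t^{1+\nu}e^{c\sin\log t}$ for $\nu>3$ and small $c$. They left open whether $\mu=t^{1+\nu(t)}$ is possible with $\nu(t)$ not asymptotically constant.

Kadar [Kad], also in flat space, constructed multi-bubble solutions with power rates. These include smooth solutions with quantized exponents and smooth multi-bubbles with any exponent above $8$. He suggests that more general rates should be accessible, and gives one extension of his ansatz with exponential concentration. See [CHS] for concentric blow-up.

On curved backgrounds, Nahas and Shahshahani [NS] obtained $\mu=t^{1+\nu}$ for **analytic, rotationally symmetric** metrics and **$1/2<\nu\le1$**. They asked whether the upper bound on $\nu$ can be removed. Ben Said [BS] proved lower bounds for type II solutions on general compactly supported perturbations of the Euclidean metric, and lists their existence as an open problem.

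### New results

**Definition.** Let $\mu$ be smooth and positive on an interval $(0,t_*]$.

**(A)** We call $\mu$ *tempered* if, for some $\nu\in(0,1]$ and all $n$,
$$|(t\partial_t)^n\mu|\le C_n\mu,\qquad \mu(t)\le Ct^{1+\nu},\qquad \frac{\mu(t')}{t'}\le C\,\frac{\mu(t)}t\quad(t'\le t).$$

**(B)** We call $\mu$ *rapid* if $\mu'>0$, $\mu(0+)=0$, and $\ell=\mu/\mu'$ satisfies
$$\lim_{t\to0}\ell'(t)=0,\qquad |\ell^{n-1}\ell^{(n)}|\le C_n\quad(n\ge1).$$

Tempered scales include $t^{1+a}|\log t|^{a'}e^{c\sin\log t}$ for all $a>0$ and $a',c\in\mathbb R$, as well as $t^{3+\sin\log|\log t|}$. Rapid scales include $\exp(-|\log t|^{1+a})$ and $\exp(-t^{-a})$ for $a>0$, and $\exp(-e^{1/t})$.

**Theorem 1.** *Let $(M,g)$ be any smooth Riemannian three-manifold, let $o\in M$, and let $\mu$ be tempered or rapid. Use normal coordinates at $o$, and let $\zeta$ be a cutoff in this chart equal to $1$ near $o$. For every small $\delta>0$ there are $T>0$, a solution*
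$$u\in C((0,T];H^1)\cap C^1((0,T];L^2)\cap L^5_{\rm loc}((0,T];L^{10})$$
*of (1) supported in the ball $B(o,\delta)$, and a pair $(u_0^*,u_1^*)$ of norm at most $\delta$ in $H^1\times L^2$, such that*
$$\|u(t)-\zeta W_{\mu(t)}-u_0^*\|_{H^1}+\|\partial_tu(t)-u_1^*\|_{L^2}\longrightarrow0\qquad(t\downarrow0). \tag{2}$$
*The solution can be chosen with the following further properties.*

1. *If $\mu$ is tempered and $0\le\sigma<\nu/2$ is given, then $(u,\partial_tu)(T)\in H^{1+\sigma}\times H^\sigma$.*
2. *If $\mu$ is rapid, then $u\in C^\infty((0,T]\times M)$.*
3. *If $g$ is rotationally symmetric near $o$, then $u$ is radial.*

**Corollary 2.** *For every continuous $F:(0,1]\to(0,\infty)$ there is a smooth, compactly supported, one-bubble type II solution of (1) with $\|u(t)\|_{L^\infty}\ge F(t)$ for all small $t$.*

*Proof.* Let $\ell=\sum c_j\psi_j$, where $(\psi_j)$ is a smooth dyadic partition of unity on $(0,1]$, and put $\mu(t)=\exp(-\int_t^1d\tau/\ell)$. If $c_j\downarrow0$ fast enough, then $\ell$ vanishes to infinite order at $0$, so $\mu$ is rapid, and $\mu\le tF^{-2}$ for small $t$. By (2), $\|u(t)\|_{L^6(|x|<\mu)}\gtrsim1$. Hence $\|u(t)\|_\infty\gtrsim\mu^{-1/2}\ge t^{-1/2}F$. ∎

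By (2), the energy norm of $u-W_\mu$ inside the light cone tends to zero, and that of $u$ outside the cone is $O(\delta)$. These are the conclusions of [NS]. Property 1 is the regularity furnished by their proof: their statement reads $H^{1+\nu}$, but their Lemma 3.3 works in $H^{1+2\alpha}$ with $\alpha<\nu/4$.

Theorem 1 thus removes the symmetry, the analyticity and both restrictions on $\nu$ from [NS]. It answers the three questions from [NS], [BS] and [DHKS] quoted above. To our knowledge, the general classes of scales and Corollary 2 are new even for radial solutions in flat space. We do not treat scales such as $t|\log t|^{-a}$.

### Method

We alternate elliptic and wave corrections, as in [KST]. As in [Kad], we use symbol bounds instead of expansions, incoming radiation, and an energy estimate with polynomial loss.

The main point is to choose every wave correction so that its value and gradient vanish at $o$. The elliptic corrections may then grow faster than linearly, and in that class the linearized operator is surjective. Consequently neither the scale nor the centre has to be modulated. For rapid scales, the wave corrections are exact solutions on the curved background, built from progressing waves [L]. The energy estimate uses a mixed energy–virial functional, in the spirit of [RS, J].

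## 2. Preliminaries

### Reduction

In normal coordinates, with $r=|x|$, we have $g_{ij}x_j=x_i$ and $g_{ij}=\delta_{ij}+O(r^2)$. Interpolating with the Euclidean metric by a radial cutoff preserves both properties. The theorem is local, so we may assume that $M=\mathbb R^3$ and that $k^{ij}=g^{ij}-\delta^{ij}$ is compactly supported, with
$$k^{ij}x_j=0,\qquad k=O(r^2),\qquad |k|\le1/16.$$
Then $r$ is the distance to $0$, and the cones $t\pm r=\text{const}$ are characteristic.

The substitution $u=(\det g)^{-1/4}U$ turns (1) into
$$\mathcal E(U):=PU-\kappa U^5=0,\qquad P=\Box-Q,\quad \Box=\partial_t^2-\Delta,\quad Q=\partial_ik^{ij}\partial_j+V.$$
Here $V\in C_c^\infty$ and $\kappa=(\det g)^{-1}=1+O(r^2)$.

Let $S=t\partial_t+x\cdot\nabla$ and $\Omega_{ij}=x_i\partial_j-x_j\partial_i$. We write $Z^I$ for any product of these fields, and $\partial=(\partial_t,\nabla)$. Since $\partial_j=r^{-1}x_j\partial_r+r^{-2}x_l\Omega_{lj}$ and $k^{ij}x_j=0$,
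$$Q=\sum\Omega_{ni}\,(r^{-4}x_nx_lk^{ij})\,\Omega_{lj}+V\qquad(r>0). \tag{3}$$
The coefficients in (3) remain bounded under every $Z^I$.

### The scales

In case (A) set $\ell=m=t$. In case (B) set $\ell=\mu/\mu'$ and $m=\mu$. Put $b=\mu/\ell$. For small $t$, in both cases,
$$|\mu^{(n)}|\lesssim\ell^{-n}\mu,\quad |\ell^{(n)}|\lesssim\ell^{1-n},\quad \frac{m'}m=\frac1\ell,\quad m^C\lesssim\mu\le\ell\le t,\quad b\to0. \tag{4}$$

In case (A) this is immediate. In case (B), $\int_0dt/\ell=\infty$ forces $\ell(0+)=0$, so $\ell=o(t)$. Also $(\log\ell)'=o((\log\mu)')$. This gives (4) and two further facts in case (B):

- For all $C$ and all $a>0$, the function $\ell^{-C}\mu^a$ is increasing near $0$ and tends to $0$.
- For fixed $C$ and small $t$, both $\ell$ and $\mu$ vary by bounded factors on $|t'-t|\le C\ell(t)$.

Fix $\gamma\in(1,5/4]$ and put $a_0=3/2-\gamma\in[1/4,1/2)$. In case (A), choose $\gamma$ so that $\sigma_0:=\nu a_0>\sigma$. Fix also $\bar\sigma\in[2/5,1/2)$, with $\bar\sigma\ge\sigma$ in case (A).

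We write $K=\{r<t\}$ for the cone and $B_t=\{x:|x|<t\}$ for its sections. The notation $O(m^\infty)$ means $O(m^N)$ for every $N$.

### Standard facts

**(F1)** The operator $L=-\Delta-5W^4$ has exactly one negative eigenvalue $-\omega_0^2$. It is simple, with an $L^2$-normalized Schwartz eigenfunction $Y$. The kernel of $L$ in $\dot H^1$ is spanned by $\Lambda W=\frac12W+y\cdot\nabla W$ and the $\partial_jW$. See [R, DM].

**(F2)** We use finite speed of propagation and the usual Sobolev energy inequalities for $P$. On time intervals of length at most $1$ we also have the Strichartz estimate [Kap]
$$\|(w,\partial_tw)\|_{L^\infty(H^1\times L^2)}+\|w\|_{L^5L^{10}}\lesssim\|(w,\partial_tw)(t_0)\|_{H^1\times L^2}+\|Pw\|_{L^1L^2}.$$

**(F3)** For $1\le j\le5$,
$$\|\varphi_1\cdots\varphi_j\|_{H^1}\lesssim\prod_i\|\varphi_i\|_{H^{1+\bar\sigma}}. \tag{5}$$
This follows from Hölder's inequality, $H^{7/5}\subset L^{30}$ and $H^{2/5}\subset L^{30/11}$. For $t\le1$,
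$$\begin{aligned}\|1_{B_t}w\varphi\|_{H^{\bar\sigma}}&\lesssim t^{-1}\|w\|_{H^1(B_t)}\|\varphi\|_{H^1},\\ \|1_{B_t}w\|_{H^{\bar\sigma}}&\lesssim t^{-1}\|w\|_{L^2(B_t)}^{1/2}\|w\|_{H^1(B_t)}^{1/2}.\end{aligned} \tag{6}$$
Indeed, $1_{B_t}$ is a multiplier on $H^{\bar\sigma}$ because $\bar\sigma<1/2$ [S], uniformly in $t$ by scaling. Extension from $B_t$ costs $O(1)$ in $L^2$ and $O(t^{-1})$ in $H^1$. Now use $H^1\cdot H^1\subset H^{1/2}$ for the first bound and interpolation for the second.

## 3. Two linear problems

### Function classes

Let $s=t+r$. Set $D=K$ in case (A) and $D=\{s>0\}$ in case (B). Define
$$\mathcal C_\theta=\{t>0,\ r\le\theta\ell(t)\}.$$
In the weights below, $\ell$ and $b$ are evaluated at $s$, and
$$\rho=\min(1,\,b+r/\ell).$$
On $\mathcal C_1$ it is equivalent to evaluate them at $t$. Outside $\mathcal C_{1/4}$ we have $\rho\simeq1$.

Consider smooth functions on the intersection of $D$ with a neighbourhood of the space-time origin, which may depend on the function. We define the class $X_p^{a,q}$ through the bounds
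$$|\partial_t^j\partial_x^\alpha v|\le C_{j,\alpha}\,\ell^{-p-j-|\alpha|}\,b^a\rho^{q-|\alpha|}\qquad\text{for all }j,\alpha. \tag{7}$$

- In case (A), we require (7) on each $\mathcal C_\theta$, $\theta<1$, with constants depending on $\theta$. We also require $|Z^Iv|\le C_I\ell^{-p}b^a\rho^q$ on $D$ for all $I$.
- In case (B), we require (7) on $D$, but allow an extra factor $\ell^{-C_{j,\alpha}}$.

We call $v$ *sharp* if (7) holds on $\mathcal C_{1/2}$ without an extra factor. A function supported in $\mathcal C_{1/2}$ and satisfying (7) belongs to the class in either case.

Indices add under multiplication. Since $b\le\rho\le1$,
$$X_p^{a,q}\subset X_{p'}^{a',q'}\qquad\text{if }p\le p',\quad a'\le a,\quad a'+q'\le a+q. \tag{8}$$
For functions vanishing on $\mathcal C_{1/4}$, the index $q$ is irrelevant. We have $\kappa\in X_0^{0,0}$ and $\kappa-1\in X_{-2}^{0,2}$. The operator $Q$ preserves every class, by $k=O(r^2)$ and, in case (A), by (3).

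Fix a smooth cutoff $0\le\chi_0\le1$ that equals $1$ on $[0,1/4]$ and vanishes on $[1/2,\infty)$. Put $\chi=\chi_0(r/\ell(t))$, extended by zero to $t\le0$. From now on $W_\mu$ means $W_{\mu(t)}$.

### The inner problem

**Lemma 3.** *For $f\in X_{5/2}^{a,\gamma-2}$ there is $v\in X_{1/2}^{a,\gamma}$, supported in $\mathcal C_{1/2}$, with $(-\Delta-5W_\mu^4)v=f$ on $\mathcal C_{1/4}$. If $f$ is sharp, so is $v$.*

*Proof.* Let $\mathcal S^q$ be the Fréchet space of functions on $\mathbb R^3$ with $|\partial^\alpha F|\lesssim\langle y\rangle^{q-|\alpha|}$. We construct a continuous linear right inverse $G:\mathcal S^{\gamma-2}\to\mathcal S^\gamma$ of $L$. Put
$$v_1(y)=\frac1{4\pi}\int\left[\frac1{|y-z|}-1_{|z|>1}\Big(\frac1{|z|}+\frac{y\cdot z}{|z|^3}\Big)\right]F(z)\,dz.$$
For $|z|>2\langle y\rangle$ the bracket is $O(|y|^2|z|^{-3})$. On the remaining region we estimate its terms separately. Since $1<\gamma<2$, we obtain $|v_1|\lesssim\langle y\rangle^\gamma$ and $-\Delta v_1=F$.

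Next,
$$\int W^4\Lambda W=-\tfrac1{10}\int W^5,\qquad\int W^4y_i\partial_jW=-\tfrac15\delta_{ij}\int W^5,$$
and the mixed pairings vanish by parity. So there is a unique affine function $v_2$ for which $F_1=5W^4(v_1+v_2)$ is orthogonal to the kernel in (F1). We have $L(v_1+v_2)=F-F_1$.

The function $F_1$ lies in the Banach space of continuous functions that are $O(\langle y\rangle^{\gamma-4})$. The operator $\mathcal K=5W^4(-\Delta)^{-1}$ is compact on this space, since it gains local regularity and two powers of decay. If $\varphi=\mathcal K\varphi$, then $(-\Delta)^{-1}\varphi\in\dot H^1$ is annihilated by $L$. Hence $I-\mathcal K$ has a four-dimensional kernel, and its range has codimension four.

By Fubini, this range is orthogonal to $\Lambda W$ and the $\partial_jW$. It therefore equals their annihilator. Using a bounded right inverse on the range, solve $(I-\mathcal K)\varphi=F_1$, and set
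$$GF=v_1+v_2+(-\Delta)^{-1}\varphi.$$
Then $LGF=F$ and $|GF|\lesssim\langle y\rangle^\gamma$. Interior elliptic estimates on balls of radius $\langle y\rangle/2$ give the derivative bounds.

Now let $F(t,y)=\mu^2(\chi f)(t,\mu y)$. On its support $\rho\simeq b\langle y\rangle$. By (4), $\partial_t^jF$ has size $\ell^{-1/2-j}b^{a+\gamma}$ in $\mathcal S^{\gamma-2}$, up to the extra factors allowed for $f$. The function $v=\chi\cdot(GF)(t,x/\mu)$ has the required properties. ∎

### The outer problem

Set $P_*=\Box$ in case (A) and $P_*=P$ in case (B).

**Lemma 4.** *For $a>0$ and $f\in X_{5/2}^{a,0}$ there is $v\in X_{1/2}^{a,3/2}$ with $P_*v=f$.*

*Proof.* Write $\mathcal A=\ell^{-1/2}b^a$. In case (B), every bound involving $\mathcal A$, or a function normalized by $\mathcal A$, may lose a power of $\ell$ depending on the number of derivatives. Call $v$ *admissible* if
$$|Z^Iv|\lesssim\mathcal A\ \text{ for all }I\quad\text{in case (A)},\qquad|\partial_t^jv|\lesssim\mathcal A\ \text{ for all }j\quad\text{in case (B)}.$$

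**Step 1: elliptic estimates.** Let $v$ be an admissible solution of $P_*v=f$. We claim that $v$ is smooth and that its traces $h_0=v(t,0)$ and $h_i=\partial_iv(t,0)$ satisfy
$$|h_0^{(j)}|+\ell|h_i^{(j)}|\lesssim\ell^{-j}\mathcal A. \tag{9}$$
We also claim that $v\in X_{1/2}^{a,3/2}$ if these traces vanish.

In case (A), fix $t$ and freeze $\mathcal A$ there. Put $y=x/t$, $v_j=\mathcal A^{-1}S^jv$ and $f_j=\mathcal A^{-1}S^j(t^2f)$. Since $t\partial_t=S-y\cdot\nabla_y$,
$$\big(-\Delta_y+(y\cdot\nabla_y)^2+y\cdot\nabla_y\big)v_j=f_j+(2y\cdot\nabla_y+1)v_{j+1}-v_{j+2}.$$
The operator on the left is elliptic for $|y|<1$.

In case (B), freeze $\ell$ and $\mathcal A$ at a given point $(t,x_1)\in D$. Work on the ball $B(0,5\ell)$ if $|x_1|\le4\ell$. Otherwise work on $B(x_1,\ell)$, where $\rho\simeq1$. On either ball, $\ell(s)$ and $b(s)$ are comparable to their frozen values. Put $y=x/\ell$, $v_j=\mathcal A^{-1}\ell^j\partial_t^jv$ and $f_j=\mathcal A^{-1}\ell^{j+2}\partial_t^jf$. Then
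$$-\ell^2(\Delta+Q)v_j=f_j-v_{j+2},$$
which is uniformly elliptic in $y$.

In both cases the $v_j$ are bounded and $|\partial_y^\alpha f_j|\lesssim\rho^{-|\alpha|}$. Interior estimates, applied for all $j$, bound $v_j$ first in $W^{1,6}_{\rm loc}$ and then in $W^{2,6}_{\rm loc}\subset C^{1,1/2}$. Iterating them shows that $v$ is smooth, and the $C^{1,1/2}$ bound gives (9).

If the traces vanish, then $v_j$ and $\nabla v_j$ vanish at $y=0$, so $|v_j|\lesssim\rho^{3/2}$. Rescale a ball of radius $c\rho$ to unit size and divide by $\rho^{3/2}$. The unknowns are then bounded, and the sources are bounded in every $C^n$. Bounds in $W^{n,6}$ for all $j$ imply bounds in $W^{n+1,6}$ for all $j$ on a smaller ball. Hence $|\partial_y^\alpha v_j|\lesssim\rho^{3/2-|\alpha|}$, which gives (7).

**Step 2: an admissible solution.** In case (A), let $v^{\rm ret}$ be the forward solution of $\Box v=1_Kf$. The fields $Z$ are tangent to $\partial K$. Moreover $[\Box,\Omega_{ij}]=0$ and $\Box S=(S+2)\Box$. So $Z^Iv^{\rm ret}$ is the forward solution with a source that is $O(1_Kt^{-5/2}b^a)$.

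The fundamental solution is positive, and $b(t')\lesssim b(t)$ for $t'\le t$. The formula for radial solutions therefore gives
$$|Z^Iv^{\rm ret}|\lesssim b(t)^a\,\frac{t-r}{r}\int_{t-r}^{t+r}\tau^{-3/2}\,d\tau\lesssim t^{-1/2}b(t)^a.$$

In case (B), cut $f$ off to a small neighbourhood of the origin and extend it by zero to $s\le0$. All its time derivatives are bounded and tend to zero at $s=0$. Let $v^{\rm ret}$ be the forward solution of $Pv=f$. Since $P$ commutes with $\partial_t$, the energy inequality in the cone $\{s\le s_1\}$ gives
$$\|\partial_t^jv^{\rm ret}(t)\|_{L^2(r\le s_1-t)}\lesssim\sup_{s\le s_1}|\partial_t^jf|\lesssim\mathcal A(s_1).$$
The elliptic equations of Step 1 and the embedding $H^2\subset L^\infty$ turn these into the required pointwise bounds.

It remains to find an admissible solution of $P_*w=0$ with the same traces $h_0,\dots,h_3$ as $v^{\rm ret}$. Then $v=v^{\rm ret}-w$ proves the lemma.

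**Step 3: prescribing the traces in case (A).** Take
$$w=\frac12\int_{-1}^1h_0(t+\lambda r)\,d\lambda+\frac34\sum_{i=1}^3x_i\int_{-1}^1(1-\lambda^2)h_i(t+\lambda r)\,d\lambda.$$
The integrals are spherical means of plane waves in dimensions three and five, respectively. If $F$ is a radial wave in dimension five, then $x_iF$ is a wave in dimension three. So $w$ is smooth in $K$, solves $\Box w=0$, and has the required traces.

By (9) and $t+\lambda r\ge t(1-|\lambda|)$,
$$|w|\lesssim t^{-1/2}b^a\int_{-1}^1(1-|\lambda|)^{-1/2}d\lambda\lesssim\mathcal A.$$
Applying $S$ replaces $h_0$ by $th_0'$ and $h_i$ by $h_i+th_i'$. Rotations act only on the factors $x_i$. Thus $w$ is admissible.

**Step 4: prescribing the traces in case (B).** For a unit vector $e$, let $\Phi$ be the signed $g$-distance to the plane $e^\perp$. Near $0$ it is smooth, and
$$|\nabla\Phi|_g=1,\qquad\Phi(0)=0,\qquad\nabla\Phi(0)=e,\qquad|\Phi|\le r.$$
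For functions $c(x)$ and $\varphi(t)$,
$$P[c\,\varphi(t+\Phi)]=-(\mathcal Tc)\,\varphi'(t+\Phi)-((\Delta+Q)c)\,\varphi(t+\Phi),$$
where $\mathcal Tc=2g^{ij}\partial_i\Phi\,\partial_jc+\partial_i(g^{ij}\partial_j\Phi)c$. Near $0$, solve the transport equations
$$\mathcal Tc_0=0,\quad c_0(0)=1,\qquad\mathcal Tc_n=-(\Delta+Q)c_{n-1}\quad(n=1,2,3).$$

Let $\varphi$ be smooth and zero on $(-\infty,0]$, and let $\varphi_n$ be its $n$-fold primitive from $0$. Let $R$ be the forward solution of
$$PR=\zeta_1(x)\,((\Delta+Q)c_3)\,\varphi_3(t+\Phi),$$
where $\zeta_1$ is a cutoff with small support, equal to $1$ near $0$. Then
$$w_e[\varphi]=\sum_{n=0}^3c_n\varphi_n(t+\Phi)+R$$
solves $Pw=0$ near $x=0$, and $\partial_tw_e[\varphi]=w_e[\varphi']$.

For $t\le1$, the source of $R$ is bounded in $H^2$ by $C\|\varphi\|_{L^1}$. So $R$ obeys the same bound in $H^3\subset C^1$. By finite speed and $\Phi\le r$, the restriction of $R$ to $\{s<s_1\}$ depends only on $\varphi|_{[0,s_1]}$. Therefore
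$$|R|+|\nabla R|\le C\int_0^s|\varphi|,\qquad|w_e[\varphi]|\le C\sup_{[0,s]}|\varphi|. \tag{10}$$
It follows that
$$\Big(w_e[\varphi](t,0),\ \int_0^t\nabla w_e[\varphi](\tau,0)\,d\tau\Big)=(1,e)\,\varphi(t)+\mathcal R_e\varphi(t),$$
where $\mathcal R_e$ is linear, commutes with $\partial_t$, and satisfies $|\mathcal R_e\varphi(t)|\le C\int_0^t|\varphi|$.

Choose unit vectors $e_1,\dots,e_4$ such that the $(1,e_n)$ form a basis of $\mathbb R^4$. By (9), the function $\mathbf h=(h_0,\int_0^th_1,\int_0^th_2,\int_0^th_3)$ extends smoothly by zero to $t\le0$. The Volterra system
$$\sum_{n=1}^4\big((1,e_n)\varphi^n+\mathcal R_{e_n}\varphi^n\big)=\mathbf h$$
is solved by its Neumann series. The series converges in every $C^j$ and gives
$$|\partial_t^j\varphi^n(t)|\le C\sup_{[0,t]}|\mathbf h^{(j)}|.$$
The function $w=\sum_nw_{e_n}[\varphi^n]$ has the required traces. It is admissible by (9) and (10). ∎

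## 4. The approximate solution

Let $U_0=\chi W_\mu$, a sharp element of $X_{1/2}^{1/2,-1}$. Fix $\eta\in(0,1/4]$. In case (A), choose it so that $t^2\lesssim b^\eta$, which is possible by (4). Put $a_n=a_0+n\eta$.

We will use the following consequence of (8). If $1\le j\le4$ and $w_1,\dots,w_j\in X_{1/2}^{a_0,\gamma}$, then
$$U_0^{4-j}w_1\cdots w_j\in X_2^{1,\,2j-3}. \tag{11}$$
Indeed, the indices of the product satisfy $a=2-j/2+ja_0\ge1$ and $a+q=2j-2$.

**Lemma 5.** *There are $v_n'\in X_{1/2}^{a_n,\gamma}$ and $v_n''\in X_{1/2}^{a_n,3/2}$ such that, with $U_{n+1}=U_n+v_n'+v_n''$,*
$$\mathcal E(U_n)\in X_{5/2}^{a_n,\gamma-2}\qquad(n\ge0).$$
*Each $v_n'$ is supported in $\mathcal C_{1/2}$, the function $v_0'$ is sharp, and $P_*v_n''\in X_{5/2}^{a_n,0}$.*

*Proof.* We have
$$\mathcal E(U_0)=\partial_t^2U_0-(\Delta U_0+U_0^5)-QU_0-(\kappa-1)U_0^5.$$
The second term is supported where $r\simeq\ell$. All four terms are sharp elements of $X_{5/2}^{1/2,-1}\subset X_{5/2}^{a_0,\gamma-2}$.

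Given $U_n$, apply Lemma 3 to $-\mathcal E(U_n)$ to obtain $v_n'$. Then
$$f=\big[\mathcal E(U_n)+(-\Delta-5W_\mu^4)v_n'\big]+(\partial_t^2-Q)v_n'$$
belongs to $X_{5/2}^{a_n,0}$, because the bracket vanishes on $\mathcal C_{1/4}$. By Lemma 4, choose $v_n''$ with $P_*v_n''=-f$.

Write $\kappa(U_{n+1}^5-U_n^5)=(5U_0^4+\mathcal B)(v_n'+v_n'')$. By (11) and $(\kappa-1)U_0^4\in X_0^{2,-2}$, we have $\mathcal B\in X_2^{1,-1}$. The new error is
$$\mathcal E(U_{n+1})=(P-P_*)v_n''+5(W_\mu^4-U_0^4)v_n'-5U_0^4v_n''-\mathcal B(v_n'+v_n''). \tag{12}$$

The first term vanishes in case (B). In case (A) it equals $-Qv_n''\in X_{1/2}^{a_n,3/2}\subset X_{5/2}^{a_n+\eta,0}$. The other three terms belong respectively to
$$X_{5/2}^{a_n+2,0},\qquad X_{5/2}^{a_n+2,-5/2},\qquad X_{5/2}^{a_n+1,\gamma-1}.$$
By (8) and $\gamma\le5/4$, each of these classes is contained in $X_{5/2}^{a_n+1/4,\gamma-2}$. ∎

From now on $\ell,\mu,m$ are evaluated at $t$ unless another argument is shown.

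**Proposition 6.** *There is a constant $C_*$ with the following property. For every $N$ there are $T_1>0$ and a smooth function $U=U_0+v$ on $K\cap\{t\le T_1\}$ such that*
$$|\kappa U^4-W_\mu^4|\le C_*\ell^{-2},\qquad\|U(t)\|_{H^1(B_t)}\lesssim1,\qquad\|1_K\mathcal E(U)(t)\|_{H^{\bar\sigma}}\lesssim m^{N+1}. \tag{13}$$

*In case (A), moreover, $\partial v(t)\in H^\sigma(B_t)$ and*
$$t\|Pv\|_{L^2(B_t)}+\|\partial v\|_{L^2(B_t)}+t^{-1}\|v\|_{L^2(B_t)}\lesssim t^{\sigma_0}. \tag{14}$$

*In case (B), $U$ is independent of $N$, is smooth on $(0,T_1]\times\mathbb R^3$, and is supported in $r<\delta$. Furthermore:*

- *$|\partial_x^\alpha U|\lesssim m^{-C_\alpha}$ for all $\alpha$.*
- *$\mathcal E(U)$ is supported in $\mathcal C_{1/2}$, and $\partial_x^\alpha\mathcal E(U)=O(m^\infty)$ for all $\alpha$.*
- *As $t\to0$, $(v,\partial_tv)$ has a limit in $H^1\times L^2$ of norm at most $\delta$.*

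*Proof.* **The potential.** Suppose that $v-v_0'-v_0''\in X_{1/2}^{a_1,\gamma}$. By (8) and (11),
$$\kappa U^4-\kappa U_0^4-4\kappa U_0^3v_0'\in X_2^{\eta,0}.$$
This expression is $o(\ell(t)^{-2})$ on $K$. In case (B) it is even bounded. Since $v_0'$ is sharp,
$$|U_0^3v_0'|\lesssim\ell^{-2}(b/\rho)^{3-\gamma}\lesssim\ell^{-2}.$$
Also $|\kappa U_0^4-W_\mu^4|\lesssim1+\mu^2\ell^{-4}$. So the first bound in (13) holds for small $t$, with a constant determined by $U_0$ and $v_0'$ alone.

**Case (A).** Take $U=U_n$ with $n$ large. We have
$$Pv=\mathcal E(U)-\mathcal E(U_0)+\kappa(U^5-U_0^5)\in X_{5/2}^{a_0,\gamma-2}.$$
This and $v\in X_{1/2}^{a_0,\gamma}$ give (14), except for the bound on $\partial v$ in $r\ge t/2$. In that region $v=\sum_{j<n}v_j''$. We claim that there
$$|\partial Z^Iv_j''|\lesssim t^{-1}(t-r)^{\sigma_0-1/2},\qquad|\nabla\partial v_j''|\lesssim t^{-1}(t-r)^{\sigma_0-3/2}. \tag{15}$$

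For $w=Z^Iv_j''$, Lemma 5 gives
$$(\partial_t+\partial_r)(\partial_t-\partial_r)(rw)=r\Box w+r^{-1}\Delta_{\mathbb S^2}w=O(t^{\sigma_0-3/2}).$$
Integrate along the outgoing ray from the point where it leaves $\mathcal C_{1/2}$, at time $2(t-r)$. Using (7) at that point and $\sigma_0<1/2$, we get
$$|(\partial_t-\partial_r)(rw)|\lesssim(t-r)^{\sigma_0-1/2}.$$
Together with the bounds on $w$, $Sw$ and $\Omega_{ij}w$, this proves the first estimate in (15).

For the second, take $w=v_j''$ and use the identity
$$(t^2-r^2)\partial_r^2w=-t^2\Box w+(S^2-S)w+2r\partial_r(w-Sw)-t^2\Big(\frac2r\partial_rw+\frac{\Delta_{\mathbb S^2}w}{r^2}\Big).$$
Its right side is $O((t-r)^{\sigma_0-1/2})$. The remaining second derivatives follow from the first estimate and $t\partial_t=S-r\partial_r$.

The first bound in (15) completes (14), and hence gives $\|U\|_{H^1(B_t)}\lesssim1$. At a fixed time, decompose $\partial v$ smoothly into dyadic pieces on which $t-r\simeq d$. By (15), such a piece is $O(d^{\sigma_0})$ in $L^2$ and $O(d^{\sigma_0-1})$ in $H^1$. The pieces are therefore summable in $H^\sigma$.

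Finally, for $r\ge t/2$, formula (12) reads
$$\mathcal E(U_n)=-Qv_{n-1}''-\kappa(U_n^5-U_{n-1}^5).$$
Use (3) and (15) in this region, and (7) in $r\le t/2$. For large $n$ we get $\|\mathcal E(U_n)\|_{H^1(B_t)}\lesssim t^{-2}$. Since $b\lesssim t^\nu$, Lemma 5 also gives $\|\mathcal E(U_n)\|_{L^2(B_t)}\lesssim t^{2N+6}$ for large $n$. Now (6) gives the last bound in (13).

**Case (B).** We first sum the corrections. Let $w_n=v_n'+v_n''$ and $\psi_n=\chi_0(|(t,x)|/\delta_n)$. Since $\ell(s)\le s\lesssim|(t,x)|$, these cutoffs obey the bounds of $X_0^{0,0}$ uniformly in $\delta_n$. Since $\ell^{-C}b^\eta\to0$, we can choose $\delta_n\downarrow0$ so that $w_n$ is defined on $D\cap\operatorname{supp}\psi_n$ and
$$|\partial_t^j\partial_x^\alpha(\psi_nw_n)|\le2^{-n}b(s)^{a_n-\eta}\rho^{\gamma-|\alpha|}\qquad(j+|\alpha|\le n).$$
Put $\bar v=\sum\psi_nw_n$ and $\bar U=U_0+\bar v$. Then $\bar U-U_n\in X_{1/2}^{a_n,\gamma}$ for every $n$, so $\mathcal E(\bar U)\in X_{5/2}^{a_n,\gamma-2}$ for every $n$. Thus every derivative of $\mathcal E(\bar U)$ is $O(\mu(s)^\infty)$ at the origin.

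Both $\bar v$ and $\partial\bar v$ are bounded, since $\gamma>1$. Multiply $\bar v$ by one more cutoff to $|(t,x)|\le\delta'$, with $\delta'$ small. This changes nothing near the origin. By dominated convergence, $(\bar v,\partial_t\bar v)$ now has a limit in $H^1\times L^2$ as $t\downarrow0$, of norm $O(\sqrt{\delta'})$.

The error is so far small in terms of $\mu(t+r)$, and we need smallness in terms of $\mu(t)$. Let $\widetilde U=(1-\chi)\bar U$. Both $\widetilde U$ and $\mathcal E(\bar U)$ are smooth up to $t=0$, because all their derivatives tend to zero at the origin. Let $z$ be the smooth local solution of
$$Pz=\kappa\big((\widetilde U+z)^5-\widetilde U^5\big)-\mathcal E(\bar U),\qquad(z,\partial_tz)|_{t=0}=0.$$
Regard this as a linear equation for $z$ with a smooth potential and source $-\mathcal E(\bar U)$. Apply the higher-order energy inequalities in the cone $\{t'\ge0,\ t'+r'\le t+\ell(t)\}$, and then Sobolev's inequality on the ball $r\le\ell(t)$. Since $\mu(t+\ell(t))\simeq\mu(t)$, we obtain $\partial_x^\alpha z=O(\mu(t)^\infty)$ on $\mathcal C_{1/2}$.

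Set $U=\bar U+z$. Then
$$\mathcal E(U)=\kappa\big[(\widetilde U+z)^5-\widetilde U^5-(\bar U+z)^5+\bar U^5\big].$$
This is supported in $\mathcal C_{1/2}$, and each of its terms contains a factor $z$. The derivatives of $U$ are bounded by negative powers of $\mu(t)$, by (7) and $\mu(s)\ge\mu(t)$. So $\partial_x^\alpha\mathcal E(U)=O(m^\infty)$.

Adding $z$ changes $\kappa\bar U^4$ by a bounded function and does not change the limit at $t=0$. Taking $\delta'$ and $T_1$ small gives the remaining claims. ∎

## 5. The linearized equation

In this section $\|\cdot\|$ is the $L^2(\mathbb R^3)$ norm and $\mathcal V=5W_\mu^4$.

**Proposition 7.** *Let $\widetilde{\mathcal V}$ be measurable, with $|\widetilde{\mathcal V}-\mathcal V|\le C_1\ell^{-2}$. There is $N_0$, depending only on $C_1,g,\mu$, with the following property. For $N\ge N_0$ and all small $T$, there is a linear map $f\mapsto\varepsilon$ giving a finite-energy solution of $(P-\widetilde{\mathcal V})\varepsilon=f$ on $(0,T]$ with*
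$$\mu\|\varepsilon(t)\|_{H^1}+\|\partial_t\varepsilon(t)\|\le Cm(t)^N\sup_{(0,T]}m^{-N}\|f\|. \tag{16}$$
*The constant $C$ is independent of $T$. If $\|f\|=O(m^{N'})$ for some $N'>N$, then the left side is $O(m^{N'})$.*

*Proof.* Write the equation as
$$\partial_t^2\varepsilon+H\varepsilon=F,\qquad H=-\partial_ig^{ij}\partial_j-\mathcal V,\qquad\|F\|\le\|f\|+C\ell^{-2}\|\varepsilon\|.$$
Define
$$\beta=\mu'/\mu,\quad\omega=\omega_0/\mu,\quad Y_\mu=\mu^{-3/2}Y(x/\mu),\quad\xi=\langle\varepsilon,Y_\mu\rangle,\quad\xi_\pm=\dot\xi\pm\omega\xi.$$
Fix $d\in(0,1)$ such that $2d\ell|\beta|\le1/8$ for all small $t$. Put
$$\phi=\tfrac12\min\Big(\frac r{d\ell},1\Big),\qquad\mathbf X=\beta\,\chi_0\Big(\frac r{d\ell}\Big)x,\qquad A=\mathbf X\cdot\nabla+\tfrac12\operatorname{div}\mathbf X.$$
Then $A$ is skew-symmetric and $|\mathbf X|\le\phi/8$. Set
$$E=\tfrac12\|\partial_t\varepsilon\|^2+\tfrac12\langle H\varepsilon,\varepsilon\rangle+\langle\partial_t\varepsilon,A\varepsilon\rangle,\qquad\mathcal N^2=E+C_2\big(\ell^{-2}\|\varepsilon\|^2+\xi_+^2+\xi_-^2\big).$$

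**Step 1: coercivity.** Let $H_0=-\Delta-\mathcal V$ and $\psi=\sqrt{1-\phi^2}$. Then
$$\langle H_0\varepsilon,\varepsilon\rangle=\langle H_0\psi\varepsilon,\psi\varepsilon\rangle+\langle H_0\phi\varepsilon,\phi\varepsilon\rangle-\int(|\nabla\phi|^2+|\nabla\psi|^2)\varepsilon^2.$$
By (F1), the first term is at least $-\omega^2\langle\psi\varepsilon,Y_\mu\rangle^2$. Here $\omega\|(1-\psi)Y_\mu\|\lesssim\ell^{-1}$. Since $r^2\mathcal V\lesssim1$, the second term is at least $\frac12\|\phi\nabla\varepsilon\|^2-C\ell^{-2}\|\varepsilon\|^2$. Finally, $|k|\le\phi^2/4$ for small $t$. Hence
$$\langle H\varepsilon,\varepsilon\rangle\ge\tfrac14\|\phi\nabla\varepsilon\|^2-2\omega^2\xi^2-C\ell^{-2}\|\varepsilon\|^2.$$
We also have $2\omega\xi=\xi_+-\xi_-$ and
$$|\langle\partial_t\varepsilon,A\varepsilon\rangle|\le\tfrac14\|\partial_t\varepsilon\|^2+\tfrac1{32}\|\phi\nabla\varepsilon\|^2+C\ell^{-2}\|\varepsilon\|^2.$$
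For a large fixed $C_2$, it follows that
$$\mathcal N^2\simeq\|\partial_t\varepsilon\|^2+|\langle H\varepsilon,\varepsilon\rangle|+\|\phi\nabla\varepsilon\|^2+\ell^{-2}\|\varepsilon\|^2+\xi_+^2+\xi_-^2. \tag{17}$$
Since $\mathcal V\lesssim\mu^{-2}$, the quantity $\mathcal N$ controls the left side of (16).

**Step 2: differential inequalities.** The following identities hold for smooth data and sources, and extend to finite-energy solutions by approximation. First,
$$\dot E=\langle F,\partial_t\varepsilon+A\varepsilon\rangle+\langle\partial_t\varepsilon,\dot A\varepsilon\rangle+\tfrac12\langle\dot H\varepsilon,\varepsilon\rangle-\langle H\varepsilon,A\varepsilon\rangle.$$
By (4) and (17), $\|A\varepsilon\|+\ell\|\dot A\varepsilon\|\lesssim\mathcal N$. Next, $\dot H=\beta(2\mathcal V+x\cdot\nabla\mathcal V)$. Integration by parts gives
$$\begin{aligned}\tfrac12\langle\dot H\varepsilon,\varepsilon\rangle-\langle H\varepsilon,A\varepsilon\rangle={}&-\beta\langle H\varepsilon,\varepsilon\rangle+\tfrac12\int(\mathbf X\cdot\nabla g^{ij})\,\partial_i\varepsilon\,\partial_j\varepsilon\\&+\tfrac12\int\big((\beta x-\mathbf X)\cdot\nabla\mathcal V\big)\varepsilon^2+\int g^{ij}(\beta\delta_j^l-\partial_j\mathbf X^l)\,\partial_i\varepsilon\,\partial_l\varepsilon\\&-\tfrac12\int g^{ij}(\partial_j\operatorname{div}\mathbf X)\,\varepsilon\,\partial_i\varepsilon.\end{aligned}$$
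We have $|\mathbf X\cdot\nabla g^{ij}|\lesssim\ell^{-1}\phi^2$. The last three integrands are supported in $r\ge d\ell/4$, where $\phi\ge1/8$. Their coefficients are $O(\ell^{-3})$, $O(\ell^{-1})$ and $O(\ell^{-2})$, respectively. By (17), every term on the right is $O(\ell^{-1}\mathcal N^2)$.

For the negative mode, note that $\|\partial_t^jY_\mu\|\lesssim\ell^{-j}$. Also $\|(H+\omega^2)Y_\mu\|\lesssim1$, because $k=O(r^2)$. Thus $\ddot\xi=\omega^2\xi+O(\ell^{-1}\mathcal N+\|f\|)$. Since $|\dot\omega|\lesssim\omega/\ell$,
$$\dot\xi_\pm=\pm\omega\xi_\pm+O(\ell^{-1}\mathcal N+\|f\|). \tag{18}$$
Finally, $|\frac d{dt}(\ell^{-2}\|\varepsilon\|^2)|\lesssim\ell^{-1}\mathcal N^2$. Combining these estimates and discarding the term $-2\omega\xi_-^2$, we obtain
$$\frac d{dt}\big(\mathcal N^2-C_2\xi_+^2\big)\le C\big(\ell^{-1}\mathcal N^2+\mathcal N\|f\|\big). \tag{19}$$

**Step 3: an a priori bound.** Take $T$ so small that $\omega\ell=\omega_0/b\ge2N$ on $(0,T]$. Let $\varepsilon$ solve the equation on $[\tau,T]$ with data $(0,cY_{\mu(\tau)})$ at time $\tau$. Set
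$$\mathsf M=\sup_{[\tau,T]}m^{-N}\mathcal N,\qquad J=\sup_{[\tau,T]}m^{-N}\|f\|+m(T)^{-N}|\xi_+(T)|.$$
By (18),
$$(m^{-N}\xi_+)'=(\omega-N/\ell)\,m^{-N}\xi_++O(\ell^{-1}\mathsf M+J),$$
and $\omega-N/\ell\ge N/\ell$. Integrating backwards from $T$ gives
$$m^{-N}|\xi_+|\le C(\mathsf M/N+J).$$
At the initial time, $\mathcal N(\tau)\lesssim|c|=|\xi_+(\tau)|$. Integrate (19) forwards, using $\int_0^t\ell^{-1}m^{2N}=m(t)^{2N}/(2N)$. This gives
$$\mathsf M^2\le C(\mathsf M/N+J)^2+C\mathsf M^2/N+C\mathsf MJ,$$
with $C$ independent of $N,\tau,T$. For $N\ge N_0$ we conclude that
$$\mathsf M\le CJ. \tag{20}$$

**Step 4: the solution operator.** The map $c\mapsto\xi_+(T)$ is affine. By (20) with $f=0$, its linear part is injective. So there is a unique $c$, linear in $f$, for which $\xi_+(T)=0$. The corresponding solutions $\varepsilon_\tau$ satisfy (16) on $[\tau,T]$, uniformly in $\tau$.

Take the weak limit of $\varepsilon_{1/n}$, locally in time, along a fixed free ultrafilter. The limit is linear in $f$, solves the equation and satisfies (16). It is continuous in the energy space because $P\varepsilon\in L^\infty_{\rm loc}L^2$.

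If $\|f\|=O(m^{N'})$, choose $T'\le T$ with $\omega\ell\ge2N'$ on $(0,T']$. The values $\xi_+(T')$ of the $\varepsilon_\tau$ are bounded uniformly in $\tau$ by the estimate already proved. Applying (20) with $(N',T')$ and passing to the limit proves the last assertion. ∎

## 6. Proof of Theorem 1

### The exact solution in the cone

By (4), fix $C_0$ with $t^{-1}\mu^{-3}\lesssim m^{-C_0}$. For $U$ as in Proposition 6, put
$$c_j=\binom5j\kappa U^{5-j}\quad(1\le j\le5),\qquad\widetilde{\mathcal V}=1_Kc_1.$$
Outside $K$ we have $W_\mu^4\lesssim\ell^{-2}$. So by (13), Proposition 7 applies with a constant $C_1$ independent of $N$. We may therefore first fix $N\ge\max(N_0,3C_0+1)$, then choose $U$, and finally take $T$ small.

By (13), $|U|\lesssim\mu^{-1/2}$ and $\|c_j\|_{H^1(B_t)}\lesssim\mu^{-2}$. Consider the Banach space with norm
$$\|f\|_N=\operatorname*{ess\,sup}_{0<t\le T}m^{-N}\|f(t)\|_{H^{\bar\sigma}},$$
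and let $\varepsilon=\varepsilon[f]$ be given by Proposition 7. By (16), $\varepsilon$ has zero Cauchy data at $t=0$. By (6) and (16), $\|\widetilde{\mathcal V}\varepsilon\|_{H^{\bar\sigma}}\lesssim m^{N-C_0}\|f\|_N$. The energy inequality for $P\varepsilon=\widetilde{\mathcal V}\varepsilon+f$ then gives
$$\|(\varepsilon,\partial_t\varepsilon)(t)\|_{H^{1+\bar\sigma}\times H^{\bar\sigma}}\lesssim m^{N-C_0}\|f\|_N. \tag{21}$$

Define
$$\Psi(f)=1_K\Big(\sum_{j=2}^5c_j\,\varepsilon[f]^j-\mathcal E(U)\Big).$$
For $f_1,f_2$ in the unit ball, (5), (6) and (21) give
$$\|\Psi(f_1)(t)-\Psi(f_2)(t)\|_{H^{\bar\sigma}}\lesssim m^{2N-3C_0}\|f_1-f_2\|_N\le m^{N+1}\|f_1-f_2\|_N.$$
By (13), $\|\Psi(0)\|_N\lesssim m(T)$. For small $T$, the map $\Psi$ is thus a contraction of the unit ball. Its fixed point yields
$$P\varepsilon=1_K\big(\kappa(U+\varepsilon)^5-\kappa U^5-\mathcal E(U)\big). \tag{22}$$
Hence $\mathcal E(U+\varepsilon)=0$ in $K$. By finite speed of propagation, $\varepsilon$ is supported in $\overline K$.

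### Rapid scales

Here $U$ is defined on all of space and $\mathcal E(U)$ is supported in $K$. So the factor $1_K$ in (22) can be dropped, and $U+\varepsilon$ is a solution on $(0,T]\times\mathbb R^3$.

Suppose that the fixed point satisfies $\|f\|_{N'}<\infty$ for some $N'\ge N$. The last assertion of Proposition 7 gives (21) with exponent $N'$. Since $\mathcal E(U)=O(m^\infty)$, the equation $f=\Psi(f)$ then gives $\|f\|_{N'+1}<\infty$. By induction, $\varepsilon=O(m^\infty)$ in $H^{1+\bar\sigma}$.

The spatial derivatives of the $c_j$ are bounded by negative powers of $m$. By (5), the right side of (22) is therefore $O(m^\infty)$ in $H^1$, and so $\varepsilon=O(m^\infty)$ in $H^2$. Since $H^n$ is an algebra for $n\ge2$, the same argument gives $(\varepsilon,\partial_t\varepsilon)=O(m^\infty)$ in every Sobolev space. The equation supplies the higher time derivatives. Thus $U+\varepsilon$ is smooth.

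### Tempered scales

On $K$ put $w=v+\varepsilon$. By (14), (21) and (22), for all small $T$,
$$\|1_KPw\|_{L^1((0,T);L^2)}\lesssim T^{\sigma_0}.$$
Extend $(w,\partial_tw)(T)$ from $B_T$ by a rescaled Sobolev extension operator. By Proposition 6 and (21), we obtain data in $H^{1+\sigma}\times H^\sigma$, supported in $r\le2T$, with $H^1\times L^2$ norm $O(T^{\sigma_0})$. With these data, solve
$$P\widetilde w=1_KPw+1_{K^c}\,\kappa\widetilde w^5$$
backwards on $[0,T]$.

For small $T$, (F2) and the contraction principle give a solution in $C([0,T];H^1)\cap C^1([0,T];L^2)\cap L^5L^{10}$. It has norm $O(T^{\sigma_0})$ and is supported in $r\le3T$. Uniqueness for the linear equation in the domain of dependence gives $\widetilde w=w$ in $K$. Since $U_0$ is supported in $r\le t/2$, the function $U_0+\widetilde w$ solves $\mathcal E=0$ on $(0,T]\times\mathbb R^3$.

### Conclusion

In both cases we have an exact solution of the form $U_0+w$. Its support is arbitrarily small, and $(w,\partial_tw)$ has an arbitrarily small limit in $H^1\times L^2$ as $t\downarrow0$. A direct computation gives
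$$\|(\det g)^{-1/4}U_0-\zeta W_\mu\|_{H^1}+\|\partial_tU_0\|_{L^2}\lesssim b^{1/2}\longrightarrow0.$$
So $u=(\det g)^{-1/4}(U_0+w)$ satisfies (2) and properties 1 and 2.

If $g$ is rotationally symmetric, average the solutions in Lemmas 3 and 4, the map in Proposition 7 and the extension operator over $O(3)$. This preserves the linear equations and all the estimates. The nonlinear steps then preserve radial symmetry by uniqueness, which proves property 3. ∎

## References

[BS] S. Ben Said, *Lower bound of the energy norm for type II blow-up solutions to the energy-critical wave equation in non-euclidean geometries*, arXiv:2607.22057.

[CHS] X. Chen, J. Holmer, S. Shen, *Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation*, arXiv:2611.41699.

[DHKS] R. Donninger, M. Huang, J. Krieger, W. Schlag, *Exotic blowup solutions for the $u^5$ focusing wave equation in $\mathbb R^3$*, Michigan Math. J. 63 (2014).

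[DM] T. Duyckaerts, F. Merle, *Dynamics of threshold solutions for energy-critical wave equation*, Int. Math. Res. Pap. (2008).

[J] J. Jendrej, *Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5*, J. Funct. Anal. 272 (2017).

[Kad] I. Kadar, *Smooth finite time singularity formation without quantization*, arXiv:2603.14985.

[Kap] L. Kapitanski, *Some generalizations of the Strichartz–Brenner inequality*, Leningrad Math. J. 1 (1990).

[KS] J. Krieger, W. Schlag, *Full range of blow up exponents for the quintic wave equation in three dimensions*, J. Math. Pures Appl. 101 (2014).

[KST] J. Krieger, W. Schlag, D. Tataru, *Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation*, Duke Math. J. 147 (2009).

[L] P. Lax, *Asymptotic solutions of oscillatory initial value problems*, Duke Math. J. 24 (1957).

[NS] J. Nahas, S. Shahshahani, *Blow up for critical wave equations on curved backgrounds*, arXiv:1303.1967.

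[R] O. Rey, *The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent*, J. Funct. Anal. 89 (1990).

[RS] P. Raphaël, J. Szeftel, *Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS*, J. Amer. Math. Soc. 24 (2011).

[S] R. Strichartz, *Multipliers on fractional Sobolev spaces*, J. Math. Mech. 16 (1967).
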